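\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\dA}{d_{\mathbb A}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fl}{\mathfrak l}
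\newcommand{\Mfr}{\mathcal M^{\mathrm{fr}}}
\newcommand{\Xfr}{\mathfrak X^{\mathrm{fr}}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sfl}{\mathrm{sf}}
\newcommand{\inst}{\mathrm{inst}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\shift}{\mathrm{shift}}
\newcommand{\pr}{\mathrm{prod}}
\newcommand{\Prym}{\mathrm{Prym}}
\newcommand{\gen}{\mathsf g}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The regularized Hitchin metric and the Ooguri-Vafa local model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nackan identified the Ooguri-Vafa symplectic form with a regularized Atiyah-Bott form on Tulli's space of framed wild harmonic bundles, and matched the corresponding metrics on the Hitchin section. We show that the regularized $L^2$-metric is hyperk\"ahler on framed moduli spaces of any rank over any curve, and that it equals the Ooguri-Vafa metric on all of Tulli's space. We also remove the shift from Nackan's semiflat theorem. We then prove the prediction of Gaiotto, Moore, and Neitzke that motivated these questions: near a nodal spectral curve, the $\mathrm{SL}(2)$ Hitchin metric of a closed surface is the semiflat metric plus one Ooguri-Vafa correction for each node, up to an exponentially small error which is uniform across the singular fibres.
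\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hitchin's hyperk\"ahler metric $g_{L^2}$ on a moduli space of Higgs bundles \cite{Hit87} is defined through a nonlinear PDE, so one can hope to describe it explicitly only in limits. For large Higgs fields, Gaiotto, Moore, and Neitzke \cite{GMN10,GMN13} proposed a description in two parts (see also \cite[Section 7]{Nei14}).
\begin{itemize}
\item Away from the discriminant locus, $g_{L^2}$ should be exponentially close to the \emph{semiflat} metric. This is now a theorem \cite{MSWW19,DN19,Fre20,Moc23}.
\item Near a generic point of the discriminant locus, $g_{L^2}$ should be modelled on the \emph{Ooguri-Vafa} metric \cite{OV96}, as happens for collapsing K3 surfaces \cite{GW00}.
\end{itemize}

Towards the second part, Tulli \cite{Tul25} found a bijection between the Ooguri-Vafa space and a set $\Xfr$ of framed harmonic bundles on $\mathbb{CP}^1$ with $\det\theta=-(z^2+2m)\,dz^2$. The residue $m$ and the parabolic weight $m^{(3)}$ both vary in $\Xfr$, and this makes the $L^2$-metric diverge. Nackan \cite{Nac24} subtracted the logarithmic divergence from the Atiyah-Bott form. Assuming the expected description of the tangent spaces, he proved that the result satisfies
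\begin{equation}\label{eq:nackan}
\Omega^\ov_\zeta=-\frac1{4\pi^2}\Omega^\reg_\zeta .
\end{equation}
He deduced an equality of metrics on the Hitchin section, which has half the dimension of $\Xfr$. He left open the metric off this section, the comparison of two magnetic angles in the semiflat version of \eqref{eq:nackan}, and the extension to higher rank and more poles.

We answer these three questions, and use the answers to prove the second part of the prediction for $\mathrm{SL}(2)$.

\subsection{A schematic guide}

Near a puncture with polar coordinates $(e^{-t},\vartheta)$, the residue and the weight supply three real parameters, while a quaternionic structure needs four. The fourth is the coefficient of $dt$ in the connection. It is removed by a gauge transformation which grows linearly in $t$, and the finite part of the $L^2$ pairing is compatible with exactly such transformations. The regularized metric is therefore governed by harmonic sections $\xi\sim\beta t+\gamma$ of the adjoint bundle. We call the linear map $\rho:\beta\mapsto\gamma$ the \emph{Robin operator}. On $\Xfr$ it is a number, and $\rho/\pi$ turns out to be the Ooguri-Vafa potential.

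The idea of combining a finite-part metric with linearly growing gauge transformations comes from Nahm's equations on a half-line, where it is due to Bielawski \cite{Bie98} (see also \cite{DKR16}).

\subsection{Detailed summary and strategy}

\subsubsection{Framed moduli spaces}
Let $\Mfr$ be the moduli space of framed $\mathrm{SU}(n)$ solutions of Hitchin's equations on a punctured curve, with fixed unramified irregular types and with varying weights and residues (Definition \ref{def:M}). Simple poles and partial flags are allowed. The regularization depends on a cutoff $L\in\R$, and $L=0$ is the choice in \cite{Nac24}.

\begin{thmA}[= Proposition \ref{prop:manifold} and Theorem \ref{thm:HK}]
The space $\Mfr$ is a smooth manifold. The regularized $L^2$-metric $g^\reg_L$ is a Riemannian hyperk\"ahler metric exactly on the open set where $\rho+L>0$, and its twistor family of symplectic forms is given by the regularized Atiyah-Bott form. Every compact subset of $\Mfr$ lies in this set for large $L$.
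\end{thmA}

For simple poles, Dimakis, Fredrickson, and Yae \cite{DFY26} recently constructed such a framed manifold together with its three closed regularized forms, following work of Collier, Fredrickson, and Wentworth \cite{CFW24}. They conjecture that the part lying over a compact set of parameters and characteristic polynomials admits a hyperk\"ahler metric. Theorem A gives a metric of this kind near every compact subset of $\Mfr$. We do not discuss the properness statement needed to put it in their form.

\subsubsection{The Ooguri-Vafa space}

\begin{thmA}[= Theorem \ref{thm:OV}]
On all of $\Xfr$, including the nodal fibre, the regularized K\"ahler forms are $4\pi^2$ times the Ooguri-Vafa forms with cutoff $\Lambda=4ie^{2L}$. In particular $g^\reg_L=4\pi^2g^\ov$.
\end{thmA}

This contains \cite[Theorems A and D]{Nac24}, with no assumption on tangent spaces. The proof does not use Stokes data. Theorem A forces the metric into Gibbons-Hawking form, the maximum principle determines the potential, and three symmetries determine the connection.

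\subsubsection{The semiflat forms}
The same symmetries settle the question about the magnetic angles. The following was known on the Hitchin section \cite[Theorem C]{Nac24}.

\begin{thmA}[= Theorem \ref{thm:sf}]
Wherever $m\ne0$ we have $\theta_m=\theta_m^\shift$, and hence $\Omega^{\ov,\sfl}_\zeta=-\frac1{4\pi^2}\Omega^{\reg,\sfl}_\zeta$.
\end{thmA}

\subsubsection{The local model}
Write $\omega_j^\inst$ for the difference between the Ooguri-Vafa K\"ahler forms and their semiflat parts. These are explicit sums of Bessel functions of a period $m$ and an angle $\theta_e$.

\begin{thmA}[= Theorem \ref{thm:local}]
Let $C$ be a closed Riemann surface of genus at least $2$. Let $\phi_0$ be a holomorphic quadratic differential with $N\ge1$ double zeros, at least one simple zero, and no other zeros. There are a neighbourhood $U$ of $\phi_0$ and $c>0$ with the following property. For all large $R$, the K\"ahler forms of the $\mathrm{SL}(2)$ Hitchin metric over $R^2U$ satisfy
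\[
\omega_j=\omega_j^\sfl+4\pi^2\sum_{i=1}^N\omega_j^\inst(m_i,\theta_{e,i})+O(e^{-cR}),\qquad j=1,2,3,
\]
after a fibre-preserving diffeomorphism. Here $m_i$ and $\theta_{e,i}$ are the period and the angle of the $i$th vanishing cycle. The estimate is uniform over $R^2U$, singular fibres included.
\end{thmA}

The main term is the model geometry of \cite{GMN10}, which Fredrickson and Zimet \cite{FZ25} constructed rigorously as a hyperk\"ahler metric. Over the discriminant locus, limiting configurations were determined by Mochizuki \cite{Moc16}. He, Horn, and Li \cite{HHL25} found the asymptotics of the restriction of $g_{L^2}$ to the closed strata of the singular fibres. We are not aware of an earlier comparison between $g_{L^2}$ and the Ooguri-Vafa model. Our gluing follows the scheme of \cite{MSWW16}, with the whole family $\Xfr$ in place of a single fiducial solution.

We do not find the best constant $c$, and Theorem D does not treat higher rank, zeros of order three or more, or differentials without a simple zero.

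\subsection{Organization of the paper}
Section \ref{sec:setup} constructs the framed moduli spaces and Section \ref{sec:metric} constructs their metrics. Sections \ref{sec:OV} and \ref{sec:sf} specialize to $\Xfr$ and its semiflat version. Section \ref{sec:local} contains the gluing argument. Throughout, $c$ and $M$ denote small and large positive constants, which may change from line to line.

\section{General background and setup}\label{sec:setup}

\subsection{Framed solutions}

Let $C$ be a compact connected Riemann surface, $D\subset C$ a nonempty finite set, and $X=C\setminus D$. Near each $p\in D$ fix a coordinate $w=e^{-u}$, where $u=t+i\vartheta$ and $t>-1$. Give $X$ a conformal metric equal to $|du|^2$ on the \emph{ends} $t\ge0$, and extend $t$ to a function which is negative elsewhere. Let $\chi$ be a cutoff function supported in the coordinate discs and equal to $1$ on the ends. On $\mathfrak{su}(n)$ we use $\langle a,b\rangle=-\tr ab$.

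A \emph{pair} $\bA=(A,\Phi)$ consists of a connection on the trivial $\mathrm{SU}(n)$-bundle and a $1$-form $\Phi=\theta-\theta^\dagger$, with $\theta$ of type $(1,0)$. Hitchin's equations
\[
F_A=\Phi\wedge\Phi,\qquad d_A\Phi=d_A{\star}\Phi=0
\]
say that $\nabla_\zeta=\zeta^{-1}\theta+d_A+\zeta\theta^\dagger$ is flat for all $\zeta\in\C^*$.

At each puncture fix a block decomposition of $\C^n$. Let $\fl_p=\fz_p\oplus\fl_p'$ be the block diagonal subalgebra of $\mathfrak{su}(n)$, split into its centre and its semisimple part. Write $\fl,\fz,\fl'$ for the direct sums over $p$. Fix irregular types $Q_p\in w^{-1}(\fz_p\otimes\C)[w^{-1}]$, possibly zero. For $\nu=(\alpha,\mu)\in i\fz\oplus(\fz\otimes\C)$, let $\bA_\nu$ be the pair
\[
d_A=d-i\chi\alpha\,d\vartheta,\qquad\theta=\chi\,(dQ+\mu\,du).
\]
We only consider \emph{regular} $\nu$. This means that for distinct blocks $j,l$ at a puncture, at least one of $Q_j-Q_l$, $\mu_j-\mu_l$, and $(\alpha_j-\alpha_l\bmod\Z)$ is nonzero.

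Let $\nabla_\nu=(d_A,\operatorname{ad}\Phi)$ for the pair $\bA_\nu$, acting on matrix-valued tensors. Let $W^k_s$ be the space of $f$ with $e^{st}\nabla_\nu^jf\in L^2$ for all $j\le k$. It does not depend on $\nu$. Since $\nabla_\nu$ is a derivation, the usual multiplication theorems hold. Put $W^\infty_s=\bigcap_kW^k_s$ and $W=\bigcup_{s>0}W_s^\infty$.

\begin{definition}[Framed moduli space]\label{def:M}
Let $\cG$ be the group of maps $X\to \mathrm{SU}(n)$ which, on each end, differ from a constant in $\exp\fl_p'$ by an element of $W$. Let $\Mfr$ be the set of solutions in $\bigcup_\nu(\bA_\nu+W)$ whose stabilizer in $\cG$ consists of scalars, modulo $\cG$.
\end{definition}

The stabilizer condition holds for irreducible solutions. It holds for all solutions if the blocks have size one, since then $\fl'=0$. The torus $\exp\fz$ acts on $\Mfr$ by changing the framing.

\subsection{The linearized equations}

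Variations $v=(a,\psi)$ of a pair carry the quaternionic structure
\[
I_1v=(\psi,-a),\qquad I_2v=(\star\psi,\star a),\qquad I_3v=(\star a,-{\star}\psi).
\]
Put $I_0=1$, and define
\[
\dA\xi=(d_A\xi,[\Phi,\xi]),\qquad\Delta=\dA^*\dA,\qquad\cD v=(\dA^*I_jv)_{j=0}^3 .
\]
Up to sign, the last three components of $\cD$ are the linearized Hitchin equations. At a solution, gauge invariance gives $\dA^*I_j\dA=0$ for $j\ge1$. Hence $\cD\cD^*$ acts as $\Delta$ on each component.

Let $\cV$ be the space of variations $v\in\chi q+W$, where $q=q(v)$ is a pair of $\fz$-valued $1$-forms with constant coefficients in $dt,d\vartheta$. Let $q_t(v)\in\fz$ be the coefficient of $dt$ in the first form. The space $\cV$ is preserved by the $I_j$. The variations of pairs in $\bigcup_\nu(\bA_\nu+W)$ are the elements with $q_t=0$, and they satisfy
\begin{equation}\label{eq:qt}
\bigl(q_t(I_1v),\,q_t(I_2v),\,q_t(I_3v)\bigr)=(2i\Im\dot\mu,\,-2i\Re\dot\mu,\,i\dot\alpha).
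\end{equation}

\begin{lemma}[Analysis on the ends]\label{lem:ends}
There is a positive continuous function $\kappa(\nu)$ with the following property. Let $\bA\in\bA_\nu+W_\delta^\infty$ be a solution, let $0<s\le\delta<\kappa(\nu)$, and let $P$ be $\cD$ or $\cD^*$.
\begin{enumerate}[(i)]
\item $P:W^{k+1}_s\to W^k_s$ is Fredholm.
\item If $f\in W^0_{-\delta}$ and $Pf\in W_s^k$, then $f\in\chi f_\infty+W_s^{k+1}$ for an $\fl$-valued constant $f_\infty$.
\item If $\xi\in W^0_{-\delta}$ and $\Delta\xi=0$, then $\xi\in\chi(\beta t+\gamma)+W$ with $\beta,\gamma\in\fl$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual theory on cylindrical ends \cite{LM85}, except that $\Phi$ may be unbounded. First let $P_\nu$ be the operator of $\bA_\nu$. On an end write $f=f^0+f^\perp$, where $f^0$ is the $\vartheta$-average of the block diagonal part. On $f^0$, the operator $P_\nu$ is $\partial_t$ times a constant orthogonal matrix.

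For an entry linking blocks $j$ and $l$, write $\theta_j-\theta_l=\varphi\,du$. If $f$ has compact support, integration by parts gives
\begin{equation}\label{eq:weitz}
\|P_\nu f\|^2=\|\nabla_\nu f\|^2+O\Bigl(\int|\partial_u\varphi|\,|f|^2\Bigr).
\end{equation}
Either $\varphi$ is constant, or $|\varphi|\to\infty$ and $|\partial_u\varphi|=o(|\varphi|^2)$. Since $\nu$ is regular, $\|\nabla_\nu f^\perp\|\ge c(\nu)\|f^\perp\|$ far out on the end. So for suitable $\kappa(\nu)$, and $f^\perp$ compactly supported far out,
\begin{equation}\label{eq:weighted}
\|e^{\varpi}f^\perp\|_{W^1_0}\lesssim\|e^\varpi P_\nu f^\perp\|_{L^2}\qquad\text{for all Lipschitz $\varpi(t)$ with $|\varpi'|\le\kappa$}.
\end{equation}
Hardy's inequality gives the same bound for $f^0$ when $\varpi=\pm st$. The difference $P-P_\nu$ has order zero and decays. These bounds for $P$ and its adjoint prove (i) for $k=0$, and give
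\[
\|f\|_{W^{k+1}_{\pm s}}\lesssim\|Pf\|_{W^k_{\pm s}}+\|f\|_{W^0_{\pm s}}
\]
for $k=0$. The commutator $[P_\nu,\nabla_\nu]$ is bounded by $|\partial_u\varphi|\lesssim|\varphi|$, so the estimate and (i) follow for all $k$ by induction.

For (ii), suppose $P_\nu f\in W^0_{s'}$ with $0\neq|s'|\le\delta$. Apply \eqref{eq:weighted} with weights $\varpi$ which equal $s't$ up to a large value of $t$ and have slope $-\delta$ afterwards. In the limit we get $f^\perp\in W^0_{s'}$. Integrating the equation for $f^0$ gives $f^0\in W^0_{s'}$, up to a constant if $s'>0$. Since $P-P_\nu=O(e^{-\delta t})$, we can apply this with $s'=-s/2$, then $s/2$, then $s$. The elliptic estimate finishes the proof.

For (iii), integrating $\Delta\xi=0$ against cutoffs of $e^{-2\delta t}\xi$ gives $\dA\xi\in W^0_{-\delta}$. As $\cD\dA\xi=0$, part (ii) shows that $\dA\xi=\cD^*(\xi,0,0,0)$ is a constant plus an element of $W$. Subtract from $(\xi,0,0,0)$ the term linear in $t$ which accounts for this constant, and apply (ii) to $\cD^*$ with some $s<\delta$.
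\end{proof}

Let $\cE$ be the space of sections of the form $\chi(\beta t+\gamma+\gamma')+W$ with $\beta,\gamma\in\fz$ and $\gamma'\in\fl'$. Then $\dA\cE\subset\cV$, and $\Lie\cG$ is the subspace $\beta=\gamma=0$. Put $\cK=\ker\Delta|_\cE$. By Lemma \ref{lem:ends}, $\Delta$ is Fredholm on the completions of $\Lie\cG$, and its cokernel is $\cK$. Indeed, a harmonic section as in (iii) is orthogonal to $\Delta(\chi\fl')$ exactly when $\beta\in\fz$. Thus
\begin{equation}\label{eq:range}
\Delta(\Lie\cG)=\cK^\perp\subset W .
\end{equation}
A harmonic section with $\beta=0$ satisfies $\dA\xi=0$, by integration by parts. By the stabilizer condition, $\Delta$ is therefore injective on $\Lie\cG$.

\subsection{The moduli space}

Put $Z=\{v\in\cV:\dA^*I_jv=0\text{ for }j=1,2,3\}$.

\begin{prop}[Smoothness]\label{prop:manifold}
$\Mfr$ is a finite-dimensional smooth manifold, with tangent spaces
\[
T_\bA\Mfr=\{v\in Z:q_t(v)=0\}/\dA\Lie\cG .
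\]
Locally it is represented by families of solutions which are smooth in every $W^k_\delta$, for some $\delta>0$.
\end{prop}

\begin{proof}
Fix $k\ge2$ and $\delta>0$. Consider the Hilbert manifold of pairs $\bA_\nu+v$ with $\kappa(\nu)>\delta$ and $v\in W^k_\delta$, and complete the gauge group in $W^{k+1}_\delta$. If $g\in\cG$ takes $\bA_\nu+v$ to $\bA_{\nu'}+v'$, then $\nu=\nu'$ and $\nabla_\nu g=gv'-vg$. By Hardy's inequality and induction, this identity bounds $g$ in the completed group in terms of $v$ and $v'$. It also shows that the action is proper.

We claim that the equations are transverse at a solution $\bA$. Their linearization has closed range by Lemma \ref{lem:ends}(i). An element of the cokernel is a vector $\eta=(0,\eta_1,\eta_2,\eta_3)\in W^0_{-\delta}$ with $\cD^*\eta=0$. By Lemma \ref{lem:ends}(ii), each $\eta_j$ is harmonic and has a limit in $\fl$. Now pair $\eta$ with the variations of $\nu$ and integrate by parts. By \eqref{eq:qt}, the central parts of the limits vanish. So $\eta_j\in\Lie\cG$, and therefore $\eta_j=0$.

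Choose a finite-dimensional space $E_0$ of compactly supported smooth sections complementary to $\cK^\perp$. By \eqref{eq:range}, the condition $\dA^*v\in E_0$ defines a slice for the gauge action. The solutions $\bA+v$ in this slice form a manifold near $\bA$, with tangent space
\[
\{v\in\cV:q_t(v)=0,\ \cD v\in E_0\oplus0\}.
\]
By Lemma \ref{lem:ends} this space is finite-dimensional and independent of $k$ and $\delta$. On the slice, $\cD v$ is a quadratic expression in $v$ plus an element of $E_0$. Hence the slice is smooth in $W^{k'}_\delta$ for every $k'$. Decreasing $\delta$ replaces the slice by a manifold of the same dimension which contains it, so the charts for different $\delta$ are compatible.
\end{proof}

\section{The regularized metric}\label{sec:metric}

\begin{definition}[Regularized pairing]
For $L\in\R$ and $v,v'\in\cV$, put
\[
g_L(v,v')=\lim_{T\to\infty}\Bigl[\int_{t\le T}\langle v,v'\rangle-2\pi(T-L)\langle q(v),q(v')\rangle\Bigr],\qquad\omega_j^L(v,v')=g_L(I_jv,v').
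\]
\end{definition}

The pairing $g_L$ is invariant under $\cG$ and the $I_j$. For any triple of $2$-forms, write
\[
\omega(\zeta)=-\frac i{2\zeta}(\omega_1+i\omega_2)+\omega_3-\frac{i\zeta}2(\omega_1-i\omega_2).
\]
Substituting $\dot\theta=\frac12(\psi+i{\star}\psi)$ into $\dot\nabla_\zeta$ shows that the integrand of $\omega^L(\zeta)$ is $-\tr(\dot\nabla_\zeta\wedge\dot\nabla_\zeta')$. In particular, the regularized Atiyah-Bott form of \cite{Nac24} is
\begin{equation}\label{eq:AB}
\Omega^\reg_\zeta=-\omega^0(\zeta).
\end{equation}

For $\xi\in\cE$ and $v\in\cV$, integration by parts gives
\begin{equation}\label{eq:green}
g_L(\dA\xi,v)=\int_X\langle\xi,\dA^*v\rangle+2\pi\langle\gamma+L\beta,\,q_t(v)\rangle .
\end{equation}
The term $2\pi T\langle\beta,q_t\rangle$ in the boundary integral has been cancelled by the regularization.

\begin{lemma}[Robin operator]\label{lem:robin}
The map $\xi\mapsto(\beta,\gamma)$ embeds $\cK$ as a Lagrangian subspace of $\fz\oplus\fz$. Let $B\subset\fz$ be its first projection. Then $B^\perp$ consists of the central limits of the sections with $\dA\xi=0$. Sending $\beta$ to the $B$-component of $\gamma$ defines a symmetric operator $\rho:B\to B$.
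\end{lemma}

\begin{proof}
The map is injective because $\Delta$ is injective on $\Lie\cG$. By \eqref{eq:green},
\begin{equation}\label{eq:green2}
\int_X\langle\xi,\Delta\xi'\rangle-\langle\Delta\xi,\xi'\rangle=2\pi\bigl(\langle\gamma',\beta\rangle-\langle\gamma,\beta'\rangle\bigr)\qquad(\xi,\xi'\in\cE),
\end{equation}
where in this formula primes refer to $\xi'$. So the image is isotropic. If $(\beta,\gamma)$ is symplectically orthogonal to it, then $\Delta(\chi(\beta t+\gamma))\in\cK^\perp$. By \eqref{eq:range}, $(\beta,\gamma)$ then lies in the image. The remaining statements are linear algebra.
\end{proof}

Let $\cH=\ker\cD|_\cV$ be the space of \emph{harmonic variations}. It is a quaternionic vector space. Let $\cH_0$ be the subspace where $q=0$.

\begin{lemma}[Harmonic variations]\label{lem:H}
There is a $g_L$-orthogonal decomposition $\cH=\cH_0\oplus\bigoplus_{j=0}^3I_j\dA\cK$. On $\cH_0$, $g_L$ is the $L^2$ inner product. Each other summand is isomorphic to $B$, and on it $g_L=2\pi\langle(\rho+L)\,\cdot\,,\cdot\,\rangle$.
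\end{lemma}

\begin{proof}
Let $v\in\cH$. Applying \eqref{eq:green} to sections with $\dA\xi=0$ shows that $q_t(I_jv)\in B$ for all $j$. Since $q(\dA\xi)=(\beta\,dt,0)$, there is a unique element of $\bigoplus I_j\dA\cK$ with the same $q$ as $v$. Orthogonality and the formula for $g_L$ follow from \eqref{eq:green}.
\end{proof}

\begin{theorem}[The regularized metric is hyperk\"ahler]\label{thm:HK}
The $\omega_j^L$ descend to smooth closed $2$-forms on $\Mfr$.
\begin{enumerate}[(i)]
\item They are nondegenerate exactly where $\rho+L$ is invertible. There $T\Mfr\cong\cH$, and $g_L|_\cH$ is a pseudo-hyperk\"ahler metric $g_L^\reg$ with K\"ahler forms $\omega^L_j$.
\item The metric is positive definite exactly where $\rho+L>0$. This set is open, and contains any given compact set when $L$ is large.
\item The torus $\exp\fz$ preserves the forms, and its moment map is a linear isomorphism applied to $\nu$. Where the torus acts freely modulo scalars, the hyperk\"ahler quotient is the moduli space with fixed $\nu$, with its ordinary $L^2$-metric.
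\end{enumerate}
\end{theorem}

\begin{proof}
Put $\cE_L=\{\xi\in\cE:\gamma=-L\beta\}$. By \eqref{eq:green},
\begin{equation}\label{eq:basic}
\omega_j^L(\dA\xi,v)=-g_L(\dA\xi,I_jv)=0\qquad\text{for }\xi\in\cE_L,\ v\in Z,\ j=1,2,3.
\end{equation}
In particular this holds for $\xi\in\Lie\cG$, so the forms descend. They are closed because on a slice they are restrictions of constant forms.

Since $q_t(\dA\xi)=\beta$, Proposition \ref{prop:manifold} gives $T\Mfr\cong Z/\dA\cE_L$, and \eqref{eq:basic} lets us compute the forms on this quotient. By Lemma \ref{lem:robin}, $\rho+L$ is invertible if and only if $\cK\cap\cE_L=0$.

Suppose this holds. Then the Lagrangians $\cK$ and $\{\gamma=-L\beta\}$ are transverse, so by \eqref{eq:range} and \eqref{eq:green2} the map $\Delta:\cE_L\to W$ is bijective. Hence each class in $Z/\dA\cE_L$ has a unique representative in $\cH$. By Lemma \ref{lem:H}, $g_L$ is nondegenerate on $\cH$, and thus so are the $\omega_j^L$.

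If instead $0\ne\xi\in\cK\cap\cE_L$, then $\beta\neq0$. So $I_3\dA\xi$ is a tangent vector with $\dot\alpha\neq0$. It lies in the kernel of $\omega_1^L$ and $\omega_2^L$ by \eqref{eq:basic}. Likewise $I_1\dA\xi$ lies in the kernel of $\omega_3^L$.

The locus where $\rho+L$ is invertible is therefore open. On it the $I_j$ and the metric are rational functions of the three forms, so they are smooth. Closedness of the forms implies integrability by \cite[Lemma 6.8]{Hit87}, whose proof does not use positivity. This proves (i).

Lemma \ref{lem:H} gives the criterion in (ii). The signature is locally constant, so the sets $\{\rho+L>0\}$ are open. They increase with $L$ and cover $\Mfr$.

Finally, $\gamma\in\fz$ generates the vector field $\dA(\chi\gamma)$, and \eqref{eq:green} gives
\begin{equation}\label{eq:moment}
\omega_j^L(\dA(\chi\gamma),v)=-2\pi\langle\gamma,q_t(I_jv)\rangle .
\end{equation}
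Together with \eqref{eq:qt}, this identifies the moment map. The tangent space of the quotient is $\cH_0$, which proves (iii).
\end{proof}

\section{The Ooguri-Vafa metric}\label{sec:OV}

\subsection{The two spaces}

Put $x_1+ix_2=-2im$, $x_3=\theta_e/2\pi$, and $\varphi=\arg m$. The Ooguri-Vafa space \cite{OV96,GW00,GMN10} is a circle bundle over $(\C\times\R/\Z)\setminus\{0\}$, completed by a point over the origin. Its K\"ahler forms are
\begin{equation}\label{eq:GH}
\omega_j^\ov=-\Theta\wedge dx_j+V\,{\star}dx_j .
\end{equation}
For the cutoff $\Lambda=4i$ we have $V=V^\sfl+V^\inst$ and $\Theta=d\theta_m/2\pi+A^\sfl+A^\inst$, where
\begin{align*}
V^\sfl&=-\frac1{2\pi}\log\frac{|m|}2,&V^\inst&=\frac1\pi\sum_{k\ge1}\cos(2\pi kx_3)K_0(4\pi k|m|),\\
A^\sfl&=-\frac{\arg(-m)}{2\pi}\,dx_3,&A^\inst&=\frac{2|m|}\pi\sum_{k\ge1}\sin(2\pi kx_3)K_1(4\pi k|m|)\,d\varphi .
\end{align*}
Changing $\Lambda$ to $4ie^{2L}$ adds $L/\pi$ to $V$. We use these formulas for all $m$, although the metric $g^\ov$ is Riemannian only where $V>0$. The twistor family is $\Omega^\ov_\zeta=\omega^\ov(\zeta)$. We put
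\[
\omega_j^\inst=-A^\inst\wedge dx_j+V^\inst{\star}dx_j,\qquad\omega_j^{\ov,\sfl}=\omega_j^\ov-\omega_j^\inst .
\]

Now let $n=2$, $X=\C$, $z=e^u$, and $H=\operatorname{diag}(1,-1)$. Take blocks of size one, and
\[
Q=\tfrac12z^2H,\qquad\mu=mH,\qquad\alpha=m^{(3)}H .
\]
Every $\nu$ is regular. A solution has $-\det\theta=(z^2+2m+o(1))\,dz^2$, so the $o(1)$ vanishes by Liouville's theorem.

Tulli's set $\Xfr$ consists of harmonic bundles with this determinant and $m^{(3)}\in(-\frac12,\frac12]$, together with a unitary frame at $\infty$. The frame is required to extend to one in which the pair is $\bA_\nu$ plus terms smooth in $w=1/z$. The element $e^{i\sigma}\in U(1)$ acts on the frame by $e^{i\sigma H/2}$. We need one result about this set \cite[Proposition 4.1, Lemmas 4.3 and 4.4]{Tul25}:
\begin{equation}\label{eq:tulli}
\text{each fibre of $(m,m^{(3)})$ is a free $U(1)$-orbit, except for a single point over $(0,0)$.}
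\end{equation}

For $m\ne0$, Tulli's identification with the Ooguri-Vafa space is
\begin{equation}\label{eq:angle}
x_3=m^{(3)},\qquad\theta_m=m^{(3)}\arg(-m)+\pi+\Upsilon,\qquad\Upsilon=\Im\int_\Gamma A_{11}.
\end{equation}
Here $\Gamma$ is the oriented line $e^{i\varphi/2}\R$. The entry $A_{11}$ is taken in a $\theta$-eigenframe along $\Gamma$ which tends to the given frame $(e_1,e_2)$ at the positive end, and to $(e_2,-e_1)$ at the negative end. The circle action adds $\sigma$ to $\Upsilon$.

\begin{theorem}[Ooguri-Vafa metric and regularization]\label{thm:OV}
The identification \eqref{eq:angle} extends to a diffeomorphism from $\Xfr$ to the Ooguri-Vafa space. Under it, $\omega_j^L=4\pi^2\omega_j^\ov$ for the cutoff $\Lambda=4ie^{2L}$. Hence $g^\reg_L=4\pi^2g^\ov$ wherever either metric is defined, and \eqref{eq:nackan} holds everywhere.
\end{theorem}

\subsection{Normal frames}

We use the following estimates of Simpson and Mochizuki \cite{Sim90}, \cite[Section 2]{Moc16}. Consider a rank $2$ harmonic bundle on the unit disc, whose Higgs field has eigenvalues $\pm\lambda$ with $|\lambda|\le\tau$, where $\tau\ge1$. On any smaller disc, $|\theta|\lesssim\tau$. If also $|\lambda|\gtrsim\tau$, then $S=\theta/\lambda$ satisfies
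\begin{equation}\label{eq:decouple}
|F_A|+|S-S^\dagger|+|d_AS|\lesssim e^{-c\tau}
\end{equation}
there. By elliptic regularity, all covariant derivatives of $\theta$ and $F_A$ are bounded by powers of $\tau$, and \eqref{eq:decouple} also holds for all covariant derivatives.

Put $\lambda=\sqrt{z^2+2m}\,dz$ and $r_m=r_0(1+|m|)^{1/2}$, where $r_0$ is a large absolute constant. On $|z|\ge r_m$, let $\bA^\ab$ be the abelian solution $d_A=d-im^{(3)}H\,d\vartheta$, $\theta=\lambda H$.

\begin{lemma}[Normal frames]\label{lem:normal}
Every $\mathrm{SU}(2)$ harmonic bundle on $\C$ with $-\det\theta=(z^2+2m)\,dz^2$ has a frame on $|z|\ge r_m$ in which $\theta$ is upper triangular, $A_{11}(\partial_t)=0$, and
\[
\bA=\bA^\ab+O(e^{-c|z|^2})
\]
with all derivatives, for some $m^{(3)}\in\R$. The constants are independent of the bundle. The frame is unique up to $e^{i(k\vartheta+\sigma)H}$ with $k\in\Z$ and $\sigma\in\R$.

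Consequently $\Xfr=\Mfr/\Z$, where $\Z$ acts through $e^{ik\vartheta H}$. The normal frame asymptotic to the framing depends smoothly on the point of $\Mfr$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:decouple} on discs of fixed size in the cylinder, where $\tau\sim|z|^2$. The $\lambda$-eigenline then has curvature and second fundamental form $O(e^{-c|z|^2})$. Choose a unit section $e_1$ of it which is parallel along rays. Its connection form converges as $t\to\infty$, and a phase depending only on $\vartheta$ makes the limit a constant multiple of $d\vartheta$. Complete $e_1$ to an $\mathrm{SU}(2)$-frame. This proves existence and uniqueness.

Suppose we are given a frame as in $\Xfr$ or $\Mfr$. Normalize the $\lambda$-eigenvector close to its first vector, and correct the phase by integrating the decaying form $A_{11}(\partial_t)\,dt$ from infinity. This gives the normal frame with the same $m^{(3)}$ and the same limit, and both steps are smooth in the families of Proposition \ref{prop:manifold}. Conversely, a normal frame satisfies the conditions of both definitions. It extends over $\C$ because $\mathrm{SU}(2)$ is simply connected.
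\end{proof}

The action of $\Z$ shifts $m^{(3)}$ and preserves $g_L$. So $\Xfr$ inherits the structures of Theorem \ref{thm:HK}.

\begin{lemma}[Poincar\'e inequality]\label{lem:poincare}
Fix a closed surface $Y$ and an annulus in it. Suppose that on the annulus the spectral cover of a pair $\bA$ is connected, $|\lambda|\ge1$, and $|S-S^\dagger|+|d_AS|\le\varepsilon$. If $\varepsilon$ is small enough, then $\|\xi\|_{L^6(Y)}\lesssim\|\dA\xi\|_{L^2(Y)}$, with a constant independent of $\bA$.
\end{lemma}

\begin{proof}
Put $\hat H=\frac i2(S+S^\dagger)$. The function $f=\langle\xi,\hat H\rangle$ is odd on the connected double cover of the annulus, so $\|f\|_{L^2}\lesssim\|df\|_{L^2}$ there. Pointwise, $|df|\lesssim|\dA\xi|+\varepsilon|\xi|$ and $|\xi|\lesssim|f|+|[\Phi,\xi]|$. Hence $\|\dA\xi\|$ controls the $L^2$-norm of $\xi$ on the annulus. Now use Kato's inequality $\bigl|d|\xi|\bigr|\le|d_A\xi|$ and the Sobolev inequality on $Y$.
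\end{proof}

\subsection{The potential}

\begin{lemma}[Gibbons-Hawking form]\label{lem:GH}
$\Xfr$ is a $4$-manifold, and $(m,m^{(3)})$ is a homeomorphism $\Xfr/U(1)\to\C\times\R/\Z$. Away from the fixed point there is a connection $\Theta$ with
\[
\omega_j^L=4\pi^2\bigl(-\Theta\wedge dx_j+(V+L/\pi)\,{\star}dx_j\bigr),\qquad V=\rho/\pi,\qquad d\Theta={\star}dV .
\]
Near the origin, $V-\frac1{4\pi|x|}$ is harmonic.
\end{lemma}

\begin{proof}
Away from the fixed point there is no nonzero $\xi$ with $\dA\xi=0$. So $B=\fz$, and there is a harmonic section $\xi=iH(t+\rho)+o(1)$. The variations $v_j=-I_j\dA\xi$, $j=1,2,3$, have $q_t=0$, and $dx_k(v_j)=\delta_{jk}$ by \eqref{eq:qt}. Thus $x=(x_1,x_2,x_3)$ is a submersion, and the dimension is $4$ by \eqref{eq:tulli}.

Let $\Theta$ be the connection with horizontal vectors $v_j$, normalized to have period $1$ on the fibres. It is smooth, since locally it is the metric connection of $g_L^\reg$ for large $L$. By Lemma \ref{lem:H}, $g_L(v_j,v_k)=4\pi(\rho+L)\delta_{jk}$. By \eqref{eq:moment} with $\gamma=iH/2$, contracting $\omega_j^L$ with the generator of the action gives $-2\pi\,dx_j$. These two facts give the formula for $\omega_j^L$. Closedness is the equation $d\Theta=\star dV$, so $V$ is harmonic.

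The fixed point is the solution $d_A=d$, $\theta=zH\,dz$. There $\cH$ contains the variation whose only nonzero entries in $(a^{0,1},\dot\theta)$ are
\[
a^{0,1}_{12}=e^{-2|z|^2}d\bar z,\qquad\dot\theta_{12}=-e^{-2|z|^2}dz .
\]
So the point is not isolated, and the dimension is $4$ there too. The action is free nearby, so locally it is the Hopf action. Therefore $\Xfr/U(1)$ is a topological $3$-manifold, and the continuous bijection $x$ is a homeomorphism by invariance of domain.

By Theorem \ref{thm:HK}(ii), $V$ is bounded below near the origin. B\^ocher's theorem shows that $V-\frac{k}{4\pi|x|}$ is harmonic for some $k\ge0$. The Hopf bundle has degree $\pm1$, so $k=1$.
\end{proof}

\begin{prop}[The Robin constant]\label{prop:V}
$\rho/\pi=V^\sfl+V^\inst$.
\end{prop}

\begin{proof}
The two sides have the same pole, so their difference is harmonic on $\C\times\R/\Z$. By the maximum principle, it suffices to show that $\rho-\rho^\sfl\to0$ uniformly as $m\to\infty$, where $\rho^\sfl=-\frac12\log(|m|/2)$.

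Put $z=\sqrt m\,y$, and use the round metric on the $y$-sphere. The eigenvalues of $\theta$ are $\pm m\sqrt{y^2+2}\,dy$. The function
\[
G=\log\Bigl|\frac{y+\sqrt{y^2+2}}{\sqrt2}\Bigr|
\]
is harmonic and odd on the spectral curve, and $G=t+\rho^\sfl+o(1)$ on the sheet of $\lambda$. Let $\chi_\varepsilon$ be a cutoff which vanishes within distance $\varepsilon$ of the branch points and equals $1$ beyond distance $2\varepsilon$. With $\hat H$ as in Lemma \ref{lem:poincare}, the section $\eta=\chi_\varepsilon G\hat H$ is single-valued and lies in $\cE$.

Near a branch point $G$ vanishes like the square root of the distance. So $\Delta(\chi_\varepsilon G)=O(\varepsilon^{-3/2})$, on a set of area $O(\varepsilon^2)$. All other terms of $\Delta\eta$ are $O_\varepsilon(e^{-c_\varepsilon|m|(1+|y|^2)})$ by \eqref{eq:decouple}. Therefore
\[
\limsup_{m\to\infty}\|\Delta\eta\|_{L^{6/5}}\lesssim\varepsilon^{1/6},\qquad\limsup_{m\to\infty}\|\eta\|_{L^6}\lesssim1 .
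\]
The section $\xi'=\xi-\eta$ is bounded, and $\|\dA\xi'\|^2=-\int\langle\Delta\eta,\xi'\rangle$. Lemma \ref{lem:poincare}, applied to an annulus around one branch point, gives $\|\xi'\|_{L^6}\lesssim\|\Delta\eta\|_{L^{6/5}}$. By \eqref{eq:green2},
\[
4\pi|\rho-\rho^\sfl|=\Bigl|\int\langle\xi,\Delta\eta\rangle\Bigr|\le\bigl(\|\eta\|_{L^6}+\|\xi'\|_{L^6}\bigr)\|\Delta\eta\|_{L^{6/5}} .
\]
Let $m\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection{The connection}

Work on the part of $\Mfr$ where $m\ne0$, and pass to the cover on which $\varphi\in\R$. There are three symmetries.
\begin{enumerate}[(a)]
\item \emph{Rotation}: pull back by $z\mapsto e^{-i\sigma/2}z$ and multiply $\theta$ by $e^{i\sigma}$. This sends $(\varphi,x_3,\Upsilon)$ to $(\varphi+\sigma,x_3,\Upsilon)$.
\item \emph{Reflection}: pull back by $z\mapsto\bar z$ and conjugate all matrix entries. This sends $(\varphi,x_3,\Upsilon)$ to $(-\varphi,x_3,-\Upsilon)$.
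\item \emph{Duality} (cf.\ \cite[Section 7]{Nac24}): replace $(A,\theta)$ by $(-A^t,\theta^t)$. This sends $(\varphi,x_3,\Upsilon)$ to $(\varphi,-x_3,-\Upsilon)$.
\end{enumerate}
All three preserve $|m|$ and every $g_L^\reg$. The first commutes with the circle action and the other two invert it. So (a) preserves $\Theta$, while (b) and (c) negate it.

\begin{proof}[Proof of Theorem \ref{thm:OV}]
The form $\Theta-d\Upsilon/2\pi$ descends to the base. By (a) and (b) it equals $f(|m|,x_3)\,d\varphi$, and by (c) the function $f$ is odd in $x_3$. The form $\frac{x_3}{2\pi}d\varphi+A^\inst$ has the same two properties. By Proposition \ref{prop:V} it also has the same exterior derivative $\star dV$. The difference is thus a constant multiple of $d\varphi$ with coefficient odd in $x_3$, so it vanishes. Using \eqref{eq:angle},
\[
\Theta=\frac{d\Upsilon+x_3\,d\varphi}{2\pi}+A^\inst=\frac{d\theta_m}{2\pi}+A^\sfl+A^\inst .
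\]
Together with Lemma \ref{lem:GH} and Proposition \ref{prop:V}, this proves the theorem where $m\neq0$.

The identification is an isomorphism of circle bundles with connection, so it extends smoothly across the axis $m=0$, $x_3\neq0$. Near the fixed point it is an isometry of punctured Riemannian balls, and it extends smoothly by the Myers-Steenrod theorem. The last claim follows from \eqref{eq:AB}.
\end{proof}

\section{Semiflat analysis}\label{sec:sf}

Let $m\ne0$. The \emph{semiflat metric} $h_\sfl$ on a bundle in $\Xfr$ makes the $\theta$-eigenlines orthogonal and flat, has the same determinant as the harmonic metric $h$, and has the same growth at infinity. On the eigenline over the spectral curve, write $h_\sfl=e^{2k}h$. The determinant fixes the even part of $k$. The odd part is the bounded odd solution of a Poisson equation whose source is smooth and rapidly decaying. So $h_\sfl$ is unique and depends continuously on the point of $\Xfr$.

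On $|z|\ge r_m$, let $(\eta_1,\eta_2)$ be the eigenframe obtained from the normal frame by a unipotent upper triangular change. There is an $h_\sfl$-unitary frame
\begin{equation}\label{eq:sfframe}
(e^f\eta_1,\ e^{-f}\eta_2)
\end{equation}
in which the semiflat pair is exactly $\bA^\ab$, and $f$ has a limit at infinity. We normalize it by $\Im f(\infty)=0$. This assigns a framed semiflat bundle to each point of $\Xfr$ with $m\ne0$.

Following \cite{Nac24}, define $\theta_m^\shift$ by \eqref{eq:angle} with the Chern connection of $h_\sfl$. The real constant $f(\infty)$ does not affect this angle. Define $\omega_j^{L,\sfl}$ by applying the regularized Atiyah-Bott integral to the semiflat connections, and put $\Omega_\zeta^{\reg,\sfl}=-\omega^{0,\sfl}(\zeta)$. The integral is computed on the spectral curve, with variations that vanish near the branch points. Riemann's bilinear relation then gives \cite[Theorem B]{Nac24}:
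\begin{equation}\label{eq:nacB}
\omega_j^{0,\sfl}=4\pi^2\omega_j^{\ov,\sfl},\quad\text{with $\theta_m^\shift$ in place of $\theta_m$}.
\end{equation}

\begin{theorem}[The shift vanishes]\label{thm:sf}
For $m\ne0$ we have $\theta_m=\theta_m^\shift$. Consequently $\Omega^{\ov,\sfl}_\zeta=-\frac1{4\pi^2}\Omega^{\reg,\sfl}_\zeta$, and
\begin{equation}\label{eq:inst}
\omega_j^L-\omega_j^{L,\sfl}=4\pi^2\omega_j^\inst\qquad\text{for every }L.
\end{equation}
\end{theorem}

\begin{proof}
Modulo $2\pi$, the difference $\theta_m-\theta_m^\shift$ is the real number
\[
\Im\int_\Gamma(D_h-D_{h_\sfl})_{11},
\]
where $D_h$ and $D_{h_\sfl}$ are the Chern connections. The integrand is a diagonal entry of a tensor, so it does not depend on the eigenframe or the framing. By \eqref{eq:tulli}, this number is a function of $(|m|,\varphi,x_3)$. Since $h_\sfl$ is unique, it is compatible with rotation and reflection. So the function is both independent of $\varphi$ and odd in $\varphi$, and hence it is zero.

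The other claims follow from \eqref{eq:nacB} and Theorem \ref{thm:OV}. The two terms on the left of \eqref{eq:inst} have the same dependence on $L$.
\end{proof}

In particular, the framed semiflat bundles are in bijection with $\Xfr|_{m\neq0}$, and in the coordinates $(m,x_3,\theta_m)$ the bijection is the identity.

\section{The local model for Hitchin's metric}\label{sec:local}

\subsection{Setup and statement}

Now let $C$ be closed, of genus $\gen\ge2$. Let $\phi_0$ be as in Theorem D, so that $1\le N<2\gen-2$. By the universal deformation theorem of Hubbard and Masur \cite[Proposition 3.1]{HM79}, near each zero of $\phi_0$ there is a coordinate $y$, depending holomorphically on $\phi$ near $\phi_0$, in which
\[
\phi=(y^2+2m_i')\,dy^2\quad\text{(at the $i$th double zero)},\qquad\phi=y\,dy^2\quad\text{(at a simple zero)}.
\]
After rescaling $\phi_0$, we may assume that the discs $|y|\le2$ are embedded and disjoint. Since $N<2\gen-2$, the evaluation of $H^0(K_C^2)$ at the double zeros is surjective. So the $m_i'$ extend to local coordinates $(m',b)$. Let $U$ be a small polydisc in these coordinates.

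Let $\cM_R$ be the space of $\mathrm{SL}(2)$-Higgs bundles with $-\det\theta=R^2\phi$ for some $\phi\in U$. They are all stable, because $\phi$ is not a square. Let $\omega_j$ be the K\"ahler forms of $g_{L^2}$. Put $m_i=Rm_i'$ and $|m|=\max|m_i|$. In the coordinate $z=\sqrt R\,y$, the differential $R^2\phi$ becomes $(z^2+2m_i)\,dz^2$.

\subsubsection*{The model forms}
If all $m_i\neq0$, the Hitchin fibre is identified with the torus of \emph{limiting configurations} \cite{MSWW16,Moc16}. These are flat connections on the complement of the zeros, with holonomy in the normalizer of the diagonal torus, which induce the spectral double cover $\Sigma$. Equivalently, they are odd flat unitary connections $a$ on $\Sigma$ with holonomy $-1$ at the branch points. The semiflat form $\omega^\sfl(\zeta)$ is minus the intersection pairing of the variations in $H^1(\Sigma,\C)$ of
\[
\zeta^{-1}R\sqrt\phi+a+\zeta R\overline{\sqrt\phi}.
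\]
Write the holonomy around the $i$th double disc as $e^{i\theta_{e,i}H}$. The model forms are
\begin{equation}\label{eq:model}
\omega_j^{\mathrm{mod}}=\omega_j^\sfl+4\pi^2\sum_{i=1}^N\omega_j^\inst(m_i,\theta_{e,i}).
\end{equation}

\subsubsection*{The model space}
Let $C^\circ$ be the complement of the discs $|y|<1$. Mark the point $y=1$ on each of the $N$ circles around double zeros, and join the marked points by a tree of paths. The group $\pi_1(C^\circ)$ is free of rank $6\gen-5-N$. There are at least two simple zeros, so we can choose generators which include these $N$ circles and one loop around a simple zero.

Fix the parallel transport along the tree and around that loop. This determines eigenframes at the marked points, up to a common sign. The holonomies of the other generators, apart from the $N$ circles, form a torus $\mathbb T$ of dimension $6\gen-6-2N$.

A limiting configuration is therefore given by $\phi$, a point of $\mathbb T$, and $N$ framed semiflat bundles with residues $m_i$. By Section \ref{sec:sf}, the space of limiting configurations is the dense open subset $\{m_i\neq0\text{ for all }i\}$ of
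\[
\cN_R=\{(\bA_1,\dots,\bA_N,b,\sigma)\in(\Xfr)^N\times\C^{3\gen-3-N}\times\mathbb T:\ (m(\bA_i)/R,\,b)\in U\}.
\]
The projection $\cN_R\to U$ is proper by Lemma \ref{lem:GH}.

Let $\tilde\Sigma_b$ be the normalized spectral curve of $\phi=(0,b)$. Variations of $b$ and $\sigma$ give classes
\[
\Bigl(\frac{R\dot\phi}{2\sqrt\phi},\ \dot a\Bigr)\in H^{1,0}(\tilde\Sigma_b)^-\oplus H^1(\tilde\Sigma_b,i\R)^- .
\]
This map is injective, so it is an isomorphism by a dimension count. The intersection pairing as above defines forms $\omega_j^\Prym$, and by Riemann's bilinear relations these come from a positive metric $g^\Prym$. It is uniformly comparable to $R^2|db|^2+|d\sigma|^2$. Put
\[
L=\tfrac12\log R,\qquad g_\pr=\bigoplus_{i=1}^Ng_L^\reg\oplus g^\Prym .
\]
By Theorem \ref{thm:OV}, the first $N$ factors are Ooguri-Vafa metrics with $\Lambda=4iR$, scaled by $4\pi^2$.

\begin{theorem}[Ooguri-Vafa local model]\label{thm:local}
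If $U$ is small and $R$ is large, the forms $\omega_j^{\mathrm{mod}}$ extend smoothly to $\cN_R$, and there is a diffeomorphism $F_R:\cN_R\to\cM_R$ over $U$ such that
\begin{align}
|F_R^*\omega_j-\omega_j^{\mathrm{mod}}|&\le Me^{-cR},\label{eq:main}\\
|F_R^*g_{L^2}-g_\pr|&\le M\Bigl(\log\frac R{1+|m|}\Bigr)^{-1/2}.\label{eq:product}
\end{align}
The norms may be taken in either $g_\pr$ or $F_R^*g_{L^2}$. The constants $c$ and $M$ are independent of $R$ and of the point.
\end{theorem}

A hyperk\"ahler metric is a rational function of its K\"ahler forms, so \eqref{eq:main} determines $g_{L^2}$ up to relative error $O(e^{-cR})$. On smooth fibres, $F_R$ need not be the usual map from a limiting configuration to its Higgs bundle, but we will see that the two are homotopic.

\subsection{Variations of the model solutions}

We need a version of Lemma \ref{lem:normal} for tangent vectors, with constants independent of $m$.

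\begin{lemma}[Uniform decay of variations]\label{lem:var}
There is an absolute constant $M_0$ with the following property. If $L\ge\log r_m+M_0$, then $g_L^\reg$ is positive at the given point of $\Xfr$. Moreover, each tangent vector of length at most $1$ has a representative $\dot\bA$ such that:
\begin{enumerate}[(i)]
\item $|\dot m|+|\dot m^{(3)}|\lesssim(L-\log r_m)^{-1/2}$;
\item on $|z|\le3r_m$, each covariant derivative of $\dot\bA$ is bounded by $L$ times a power of $r_m$;
\item on $|z|\ge3r_m$, $\dot\bA$ is the variation in the normal frame, and $\dot\bA=\dot\bA^\ab+O(Le^{-c|z|^2})$ with all derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T=\log r_m$ and let $v\in\cH$. For $t\ge T$, write $v=q+v'$ in the normal frame, and let $v^\off$ be the off-diagonal part. There $\cD=\cD^\ab+\tau$, where $\tau=O(e^{-c|z|^2})$ has order zero. The operator $\cD^\ab$ preserves the diagonal and off-diagonal parts, and the diagonal part of $\tau v$ involves only $v^\off$.

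Integrating the equation for the zero mode $v^0$ from infinity gives $\int_T^\infty|v^0-q|\,dt\lesssim\|v^\off\|_{L^2(t>T)}$. This bounds the cross term $\int\langle q,v'\rangle$ in $g_L(v,v)$, and so
\[
g_L(v,v)\ge\|v\|^2_{L^2(t<T)}+\tfrac12\|v'\|^2_{L^2(t>T)}+2\pi(L-T-M)|q|^2 .
\]
Taking $M_0=2M+1$ proves positivity and (i). If $g_L(v,v)\le1$, interior elliptic estimates now bound $v$ and its covariant derivatives by powers of $r_m+|z|$.

For off-diagonal $f$ supported in $t\ge T$, the computation \eqref{eq:weitz} gives $\|\cD^\ab f\|\gtrsim\||z|^2f\|$, provided $r_0$ is large. This estimate survives the insertion of the weights $\exp\min(c'|z|^2,k)$, if $c'<c$ is small. Apply it to $v^\off$, cut off between $|z|=r_m$ and $2r_m$, and let $k\to\infty$. We get
\[
\|e^{c'|z|^2}v^\off\|_{L^2(|z|>2r_m)}\lesssim e^{4c'r_m^2}.
\]
Hence $v^\off=O(e^{-c|z|^2})$ with all derivatives on $|z|\ge\frac52r_m$, for a new $c$. The diagonal part of $v'$ solves the flat equation with source $-\tau v^\off$. By \eqref{eq:weighted} and the zero mode equation, it is $O(e^{-c(t-T)})$ there.

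The variation in the normal frame is $v+\dA\xi$ for some $\xi\in\cE_L$. The condition $\dot\theta_{21}=0$ expresses $\xi^\off$ as an entry of $v^\off$ divided by $2\lambda$. The condition $\dot A_{11}(\partial_t)=0$ determines $\partial_t\xi_{11}$. Integrating from infinity, where $\xi=-q_t(v)(t-L)+o(1)$, gives $|\xi_{11}|\lesssim L+t$, and similarly for derivatives. So the off-diagonal entries of $v+\dA\xi$ are $O(Le^{-c|z|^2})$.

The diagonal of $\dot\theta$ is exactly $\dot\lambda H$. Finally, $A_{11}+im^{(3)}d\vartheta$ is the radial integral from infinity of the curvature of the eigenline. By Hitchin's equation this curvature is quadratic in the off-diagonal entries, so its variation satisfies the same bound. This proves (iii). Cutting off $\xi$ between $\frac52r_m$ and $3r_m$ gives (ii).
\end{proof}

\subsection{Gluing}

Take $U$ small and $R$ large enough that $6r_{m_i}\le\sqrt R$ and that Lemma \ref{lem:var} applies with $L=\frac12\log R$. Choose diffeomorphisms $\Psi_\phi$ of $C$, smooth in $\phi$ and with $\Psi_{\phi_0}=\mathrm{id}$, which make the coordinates $y$ independent of $\phi$ on the discs. We pull everything back by $\Psi_\phi$. The complex structure then varies smoothly with $\phi$ outside the discs. Let $\chi_0(|y|)$ equal $1$ for $|y|\le\frac12$ and $0$ for $|y|\ge\frac34$.

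Given a point of $\cN_R$, we build a Higgs bundle with a hermitian metric from three kinds of pieces.
\begin{itemize}
\item On $C^\circ$, take the flat connection specified by $\sigma$ and the angles $\theta_{e,i}$, with the Higgs field whose eigenvalues are $\pm R\sqrt\phi$. This is an exact solution.
\item On a simple disc, put $z=R^{2/3}y$ and take the fiducial solution \cite{MSWW16}. It has $-\det\theta=z\,dz^2$ and metric $\operatorname{diag}(|z|^{1/2}e^{\ell},|z|^{-1/2}e^{-\ell})$ in a suitable holomorphic frame, with $\ell=O(e^{-c|z|^{3/2}})$. Replace $\ell$ by $\chi_0\ell$. Near the boundary the result is isomorphic to the outer solution. The isomorphism is unique up to a sign, which extends over the disc.
\item On the $i$th double disc, take $\bA_i$. For $|y|\ge\frac12$ use the eigenframe $(\eta_1,\eta_2)$. In it $\theta=\lambda H$, the operator $\bar\partial_E$ is diagonal, and $h=n^\dagger n$ with $n$ unipotent. Multiply the off-diagonal entry of $n$, and the difference $\bar\partial_E-\bar\partial^\ab$, by $\chi_0$. The Higgs field stays holomorphic, and near the boundary the pair is $\bA^\ab$. Attach it to the outer solution by matching the frames at the marked point.
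\end{itemize}
The result is a Higgs bundle with $-\det\theta=R^2\phi$. It defines a smooth map $F_R:\cN_R\to\cM_R$ over $U$. Call the glued metric $h^{\mathrm{app}}$.

For a tangent vector of $g_\pr$-length at most $1$, we represent the variation of the glued pair as follows. On the simple discs it is zero. On the double discs it comes from Lemma \ref{lem:var}. On $C^\circ$ the flat connection varies by a closed odd form $\dot a$, which is standard near the boundary and depends linearly and boundedly on $\dot\sigma$ and the $\dot\theta_{e,i}$.

\begin{lemma}[Correction to an exact solution]\label{lem:correct}
The harmonic metric of the glued Higgs bundle is $h^{\mathrm{app}}e^s$, where $s$ and its first variations are $O(e^{-cR})$ in $H^2$.
\end{lemma}

\begin{proof}
We use Sobolev norms defined by the glued connection and a metric on $C$ which is independent of $R$. By Kato's inequality, the Sobolev constants are uniform. Write Hitchin's equation for $h^{\mathrm{app}}e^s$ as $\mathcal F(s)=0$.

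The error $\mathcal F(0)$ is supported where $\frac12\le|y|\le\frac34$. By Lemmas \ref{lem:normal} and \ref{lem:var}, it and its first variations are $O(e^{-cR})$. The Higgs field, the curvature, the variation of the pair, and their covariant derivatives are $O(R^M)$. So on the unit ball of $H^2$, the first two derivatives of $\mathcal F$ in $s$ are $O(R^M)$, and so is its mixed derivative in $s$ and the parameters.

The linearization of $\mathcal F$ at $0$ is a constant multiple of $\Delta$, up to $O(e^{-cR})$. Lemma \ref{lem:poincare}, applied to an annulus in $C^\circ$ around a simple zero, gives $\|s\|_{L^2}\lesssim\|\Delta s\|_{L^2}$. The Bochner formula then gives $\|s\|_{H^2}\lesssim R^M\|\Delta s\|_{L^2}$. The contraction mapping theorem now yields a solution with $\|s\|_{H^2}\lesssim e^{-cR}$. Differentiating $\mathcal F(s)=0$ in the parameters gives the same bound for the variations of $s$.
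\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
\emph{Step 1: comparison with the model forms.} Let $|\zeta|=1$. For any smooth family of solutions, $\omega(\zeta)=-\int_C\tr(\dot\nabla_\zeta\wedge\dot\nabla'_\zeta)$. Pulling back by $\Psi_\phi$ changes $\dot\nabla_\zeta$ by a Lie derivative. This is exact because $\nabla_\zeta$ is flat, so the integral is unchanged. By Lemma \ref{lem:correct} we may then use the glued pair instead, at the cost of an error $O(e^{-cR})$.

The simple discs contribute nothing. Let $\omega^\circ$ be the contribution of $C^\circ$. The $i$th double disc is the region $t\le L$ in the $z$-plane. By Lemma \ref{lem:var} it contributes $\omega^L(\zeta)-\mathcal T_i+O(e^{-cR})$, where $\mathcal T_i$ is the same integral for $\bA^\ab$ over $t\ge L$, with the constant limit of its integrand subtracted. Writing a subscript $i$ for the $i$th factor of $\Xfr$, we get
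\begin{equation}\label{eq:split}
F_R^*\omega(\zeta)=\omega^\circ+\sum_i\bigl(\omega^L(\zeta)_i-\mathcal T_i\bigr)+O(e^{-cR})
\end{equation}
in the norm of $g_\pr$. The main term is smooth on $\cN_R$.

Where all $m_i\ne0$, apply the same decomposition to the limiting configurations. These equal $\bA^\ab$ near the double circles, and they agree with the glued pairs on $C^\circ$. So we have the exact formula
\[
\omega^\sfl(\zeta)=\omega^\circ+\sum_i\bigl(\omega^{L,\sfl}(\zeta)_i-\mathcal T_i\bigr).
\]
By \eqref{eq:inst}, the main term of \eqref{eq:split} is $\omega^{\mathrm{mod}}(\zeta)$. This proves the smooth extension, and it proves \eqref{eq:main} in the norm of $g_\pr$.

\emph{Step 2: comparison with the product.} Put $\varepsilon=(\log\frac R{1+|m|})^{-1/2}$. It is as small as we like if $U$ is small and $R$ is large. For a vector of $g_\pr$-length at most $1$, Lemma \ref{lem:var}(i) gives $|\dot m_i|+|\dot\theta_{e,i}|\lesssim\varepsilon$. Since $\dot\lambda=\dot m_i(1+O(m_i/z^2))\,du$, it follows that $\mathcal T_i=O(\varepsilon)$.

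On $C^\circ$, the variation of the abelian connection is $O(\varepsilon)$ plus the bounded variation caused by $(\dot b,\dot\sigma)$. The latter is a closed form which vanishes near the boundary. At $m'=0$ it represents the class on $\tilde\Sigma_b$ used to define $\omega^\Prym$, and it depends smoothly on $m'$. Hence $\omega^\circ=\omega^\Prym(\zeta)+O(\varepsilon+|m'|)$, and $|m'|\lesssim\varepsilon$.

By \eqref{eq:split}, the forms $F_R^*\omega_j$ are within $O(\varepsilon)$ of the forms of $g_\pr$. In particular they are nondegenerate. The two spaces have the same dimension, so $F_R$ is a local diffeomorphism. A hyperk\"ahler metric is a rational function of its K\"ahler forms, so \eqref{eq:product} follows. This also shows that the two norms in the statement are uniformly equivalent.

\emph{Step 3: $F_R$ is bijective.} The map $F_R$ is a proper local diffeomorphism, so over each component of $\cM_R$ it is a finite covering, possibly empty. The smooth Hitchin fibres are dense. It therefore suffices to show that $F_R$ is bijective on such a fibre.

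There, let $F^\sfl$ be the homeomorphism which sends a limiting configuration to its Higgs bundle. It is obtained by gluing the same Higgs bundles as for $F_R$, but using the frames \eqref{eq:sfframe} on the double discs. In the frame $(\eta_1,\eta_2)e^{(1-\chi_0)fH}$, its $\bar\partial$-operator differs from the one we glued by $-f\,\bar\partial\chi_0\,H$. The function $f$ depends continuously on the point of the fibre. Multiplying this term by a parameter in $[0,1]$ gives a homotopy from $F_R$ to $F^\sfl$ within the Hitchin fibre. A covering of connected tori which is homotopic to a homeomorphism has one sheet.
\end{proof}

\end{document}
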